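\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theo*}{Theorem}
\newtheorem*{coro*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\cbr}{c\mathcal{BR}ing}

\title{Binomial rings and groups of self-equivalences}
\author{Claude}
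\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the groups of self-homotopy equivalences of simply connected finite complexes are exactly the congruence subgroups of linear algebraic groups over $\Q$. This solves Kahn's realization problem for these complexes. In particular, every finite group occurs.
\end{abstract}

\maketitle

For a space $X$, let $\E(X)$ be the group of homotopy classes of self-homotopy equivalences of $X$. The realization problem, which goes back to Kahn \cite{kahn1,kahn2} (see also \cite{arkowitz}), asks which groups are of this form. In this paper we solve it for simply connected finite complexes. The known restriction on such groups is the following.

\begin{theo*}[Sullivan \cite{sullivan}, Wilkerson \cite{wilkerson}]
Let $X$ be a simply connected finite complex. There is a linear algebraic group $G$ over $\Q$ and a homomorphism $\E(X)\to G(\Q)$ with finite kernel and arithmetic image. In particular, $\E(X)$ is finitely presented.
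\end{theo*}

In the opposite direction, there is a general existence theorem for rational spaces.

\begin{theo*}[Costoya--Viruel \cite{costoyaviruel}]
Every finite group is isomorphic to $\E(X)$ for some simply connected rational space $X$.
\end{theo*}

The first theorem describes $\E(X)$ only up to finite groups. The spaces in the second have rational vector spaces as homology groups, so they are not finite complexes. In both cases the missing information is integral. The torsion in the homotopy groups of a finite complex produces self-equivalences that a Sullivan model does not see, and it obstructs others that the model predicts.

Call a group a \emph{congruence group} if it is isomorphic to a subgroup of $G(\Z)$ containing a principal congruence subgroup, for some algebraic subgroup $G\subset\GL_m$ defined over $\Q$. We do not require $G$ to be connected or reductive. Our main result is as follows.

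\begin{theo*}
A group is isomorphic to $\E(Y)$ for some simply connected finite complex $Y$ if and only if it is a congruence group.
\end{theo*}

\begin{coro*}
Every finite group and every finitely generated abelian group is the group of self-homotopy equivalences of a simply connected finite complex. So are the groups $\GL_m(\Z)$, $\SL_m(\Z)$, $\mathrm{Sp}_{2m}(\Z)$ and all their congruence subgroups.
\end{coro*}

The restriction comes from Horel's model of integral homotopy types by cosimplicial binomial rings \cite{horel}. This model gives a meaning to self-equivalences of $X$ with coefficients in any binomial ring. We take as coefficients the ring of polynomials on Sullivan's group $G$ that are integer-valued on a principal congruence subgroup. Over such a ring there is a universal self-equivalence of $X$, and evaluating it embeds the congruence subgroup in $\E(X)$.

The converse is an explicit construction and does not use binomial rings. Given a congruence group $\Gamma$, we write $\Gamma\times\{\pm1\}$ as the symmetry group of one integral form. We use this form as a $k$-invariant to get a finite complex $X$ with $\E(X)=\Gamma\times\{\pm1\}$. The central sign is removed by passing to a fibration with fiber $X$ over a Moore space at a well-chosen prime.

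\subsection*{Related work}

Oka \cite{oka} and Maruyama \cite{maruyama} constructed finite complexes with cyclic groups of self-equivalences, and Benkhalifa \cite{benkhalifa} obtained realization results for $p$-local spaces. To our knowledge, the corollary is new already for finite groups. Encoding a group in polynomial $k$-invariants is the method of \cite{costoyaviruel}, and Proposition \ref{prop:form} is an elementary relative of the realization of algebraic groups as stabilizers in \cite{gordeevpopov}. Theorem \ref{theo:necessary} is in the spirit of Sullivan's arithmetic square, and it relies on the Sullivan--Wilkerson theorem. Lemma \ref{lemm:free} is a topological counterpart of the projectivity of Lie powers of relation modules \cite{kovacsstohr}.

Horel's model builds on work of Ekedahl and To\"en, for which we refer to \cite{horel}. Other versions of it are due to Antieau and to Kubrak--Shuklin--Zakharov. They are compared in \cite{ahkn}.

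\subsection*{Conventions}

We write $\map$ for derived mapping spaces and $\Aut(X)$ for the space of self-equivalences of $X$, so that $\E(X)=\pi_0\Aut(X)$. Higher homotopy groups of $\Aut(X)$ are based at the identity. A lattice is a free abelian group of finite rank. For a torus $T$, a $T$-spectrum is a local system of spectra on $BT$.

\section{Congruence groups}

\begin{defi}
Let $G\subset\GL_m$ be an algebraic subgroup defined over $\Q$. We put $G(\Z)=G(\Q)\cap\GL_m(\Z)$, and we let $G(\Z,N)$ be the subgroup of matrices congruent to $1$ modulo $N$. A \emph{congruence group} is a group isomorphic to some $\Gamma$ with
\[G(\Z,N)\subset\Gamma\subset G(\Z)\]
for some $G$ and some $N\geq1$.
\end{defi}

Finite groups are congruence groups, by means of permutation matrices. The class is closed under finite products and contains $\Z$. Thus the corollary in the introduction follows from the main theorem.

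\begin{prop}\label{prop:tensors}
The following conditions on a group $\Gamma$ are equivalent.
\begin{enumerate}
\item It is a congruence group.
\item It is isomorphic to $H(\Z)$ for an algebraic subgroup $H\subset\GL_m$ defined over $\Q$.
\item It is isomorphic to the common stabilizer in $\GL(V)$ of finitely many tensors $w_i\in V^{\otimes a_i}\otimes(V^*)^{\otimes b_i}$, for some non-zero lattice $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (3) implies (2) and (2) implies (1).

Assume (1) and put $\Phi=\Gamma/G(\Z,N)\subset\GL_m(\Z/N)$. Consider the ring
\[\mathcal{L}=M_m(\Z)\times_{M_m(\Z/N)}\Z[\Phi].\]
It is a lattice of full rank in $M_m(\Q)\times\Q[\Phi]$, on which the algebraic group $H=G\times\Phi$ acts faithfully by left multiplication. An element $(g,\phi)\in H(\Q)$ preserves $\mathcal{L}$ if and only if it is a unit of $\mathcal{L}$. This means that $g\in G(\Z)$ and that $g$ reduces to $\phi$. So the stabilizer of $\mathcal{L}$ is isomorphic to $\Gamma$, which gives (2).

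Assume (2) and put $V=\Z^m$. By Chevalley's theorem \cite[Proposition 3.1]{deligne}, $H$ is the stabilizer of a line in a finite direct sum of tensor spaces of $V\otimes\Q$. Let $w$ be a non-zero integral vector on this line. The group $H(\Z)$ acts on $w$ by signs, so it fixes $w\otimes w$. Conversely, an element of $\GL(V)$ fixing $w\otimes w$ preserves the line. The components of $w\otimes w$ are the required tensors.
\end{proof}

\section{Self-equivalences with binomial coefficients}

A \emph{binomial ring} is a torsion-free commutative ring that is closed under the operations $a\mapsto\binom{a}{n}$. Examples are $\Z$ and all commutative $\Q$-algebras. Let $\cbr$ be the $\infty$-category of cosimplicial binomial rings up to quasi-isomorphism. Its limits are computed on underlying cochain complexes, and its coproduct is the tensor product \cite[Section 3]{horel}. For a simplicial set $Y$ and a binomial ring $R$, put
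\[Y(R)=\map_{\cbr}(\Z^Y,R).\]
We use the following results of Horel. Statement (3) is established in the course of the proof of (1).

\begin{theo}[{\cite[Sections 4 and 5]{horel}}]\label{theo:horel}
Let $Y$ be simply connected and of finite type.
\begin{enumerate}
\item The unit $Y\to Y(\Z)$ is a weak equivalence.
\item The algebra $\Z^{K(\Z,n)}$ is free on one generator of degree $n$. Hence $K(\Z,n)(R)\simeq K(R,n)$.
\item On such spaces, the functor $Y\mapsto Y(R)$ preserves finite products, fiber sequences and the limits of Postnikov towers.
\end{enumerate}
\end{theo}

\begin{lemm}\label{lemm:colimits}
For $Y$ simply connected and of finite type, the functor $R\mapsto Y(R)$ preserves filtered colimits.
\end{lemm}

\begin{proof}
Let $\pi$ be a finitely generated abelian group. A free resolution of $\pi$, together with Theorem \ref{theo:horel} and the flatness of $R$, gives $K(\pi,n)(R)\simeq K(\pi\otimes R,n)$. So $Y(R)$ is the limit of a tower of principal fibrations with fibers $K(\pi_nY\otimes R,n)$, naturally in $R$. Each stage preserves filtered colimits, and each homotopy group of the limit is attained at a finite stage that is independent of $R$.
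\end{proof}

For the rest of this section, $X$ is a simply connected finite simplicial set.

\begin{cons}
For a binomial ring $R$, let $\End(R)$ be the endomorphism monoid of $R^X=\Z^X\otimes R$ in the $\infty$-category of objects of $\cbr$ under $R$, with the opposite multiplication. Base change makes it a functor of $R$. Its underlying space is
\[\End(R)\simeq\map_{\cbr}(\Z^X,R^X)\simeq\map(X,X(R)).\]
Let $\End(R)^\times$ be the union of the invertible components, and put $\G(R)=\pi_0\End(R)^\times$.
\end{cons}

By Theorem \ref{theo:horel}, we have $\G(\Z)=\E(X)$. Since $X$ is finite, Lemma \ref{lemm:colimits} shows that $\G$ preserves filtered colimits. On $\Q$-algebras, $\G$ is Sullivan's algebraic group, as we now recall.

\begin{prop}\label{prop:rational}
There is a linear algebraic group $G$ over $\Q$ with $\G(R)\cong G(R)$, naturally in the $\Q$-algebra $R$. The homomorphism $\iota:\E(X)\to G(\Q)$ has finite kernel and arithmetic image.
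\end{prop}

\begin{proof}
Over $\Q$, every commutative algebra is binomial. Cosimplicial commutative $\Q$-algebras have the same homotopy theory as commutative cochain algebras, and $\Q^X$ corresponds to the polynomial forms on $X$ \cite[Part 2, Chapters 6 and 7]{fresse}. Let $\mathcal{M}$ be the minimal model of a Postnikov section of $X$ above the dimension of $X$. It is finitely generated. By obstruction theory, $\G(R)$ is the group of homotopy classes of $R$-linear self-equivalences of $\mathcal{M}\otimes R$, with the opposite multiplication.

By minimality, these self-equivalences are automorphisms, so they are the $R$-points of a linear algebraic group. Those that are homotopic to the identity are the exponentials of the derivations $[d,i]$, where $i$ is an $R$-linear derivation of degree $-1$. They are the $R$-points of a unipotent normal subgroup. This is \cite[Section 6]{sullivan}, whose proof is unchanged over $R$ (see also \cite{berglundzeman}). Let $G$ be the quotient. Torsors under a unipotent group over an affine $\Q$-scheme are trivial, so $G(R)$ is the quotient of the groups of $R$-points. The last statement is the Sullivan--Wilkerson theorem \cite[Theorem 10.3]{sullivan}.
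\end{proof}

Let $R$ be a $\Q$-algebra with an augmentation $\epsilon:R\to\Q$. Then $R^+=\epsilon^{-1}(\Z)$ is a binomial ring, with maps $\Z\to R^+\to\Z$.

\begin{lemm}\label{lemm:glue}
The inclusion $R^+\subset R$ induces an isomorphism
\[\ker\big(\G(R^+)\to\G(\Z)\big)\cong\ker\big(G(R)\to G(\Q)\big).\]
\end{lemm}

\begin{proof}
Since $\epsilon$ is surjective, $R^+$ is the homotopy pullback of $R\to\Q\leftarrow\Z$. The functor $\End(-)$ preserves this pullback, and so does $\End(-)^\times$. We get an exact sequence
\[\pi_1\End(R)^\times\times\pi_1\End(\Z)^\times\to\pi_1\End(\Q)^\times\to\G(R^+)\to G(R)\times_{G(\Q)}\G(\Z)\to1.\]
The first map is surjective because the unit $\Q\to R$ is a section of $\epsilon$. So $\G(R^+)$ is the fiber product, and the lemma follows.
\end{proof}

\begin{theo}\label{theo:necessary}
The group $\E(X)$ is a congruence group.
\end{theo}

\begin{proof}
An arithmetic group preserves a lattice in every representation. We may therefore choose $G\subset\GL_m$ so that $\iota(\E(X))\subset G(\Z)$. For $k=1,2$, let $\OO_k$ be the coordinate ring of $G^k$, augmented by evaluation at the identity. Put
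\[B_{k,N}=\{\varphi\in\OO_k:\varphi(G(\Z,N)^k)\subset\Z\}.\]
This is a binomial ring. An element of $\OO_k^+$ is a rational polynomial in the entries of the matrices $g_i-1$ and $g_i^{-1}-1$, with integral constant term. It lies in $B_{k,N}$ as soon as $N$ clears its denominators. Thus $\OO_k^+$ is the filtered union of the rings $B_{k,N}$, and
\[\G(\OO_k^+)=\operatorname{colim}_N\G(B_{k,N}).\]

The universal point $u\in G(\OO_1)$ maps to the identity of $G(\Q)$. By Lemma \ref{lemm:glue}, it has a unique lift $\tilde u\in\G(\OO_1^+)$ that maps to the identity of $\G(\Z)$. Let $\mu:G^2\to G$ be the multiplication. For $\gamma\in\E(X)$, let $c_\gamma:G\to G$ be conjugation by $\iota(\gamma)$. We claim that
\[\mu^*\tilde u=\mathrm{pr}_1^*\tilde u\cdot\mathrm{pr}_2^*\tilde u\ \text{ in }\G(\OO_2^+),\qquad
\gamma\tilde u\gamma^{-1}=c_\gamma^*\tilde u\ \text{ in }\G(\OO_1^+).\]
Indeed, in each equation both sides map to the identity of $\G(\Z)$ and have the same image in $G(\OO_k)$, so Lemma \ref{lemm:glue} applies.

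Choose $N\geq2$ such that $\tilde u$ is defined over $B_{1,N}$, the first equation holds over $B_{2,N}$, and the second holds over $B_{1,N}$ for all $\gamma$ in a finite generating set of $\E(X)$. Evaluation at $g\in G(\Z,N)$ is a ring map $B_{1,N}\to\Z$. Let $\sigma(g)\in\G(\Z)=\E(X)$ be the image of $\tilde u$ under this map. Then $\iota\sigma(g)=g$. By the first equation, $\sigma$ is a homomorphism. By the second, its image is a normal subgroup.

The quotient $\Phi=\E(X)/\sigma(G(\Z,N))$ is finite, since $\iota$ has finite kernel and $G(\Z,N)$ has finite index in $G(\Z)$. The homomorphism $\E(X)\to G(\Z)\times\Phi$ is injective, and its image contains $G(\Z,N)\times\{1\}$. If we represent $\Phi$ by permutation matrices, this last group is the principal congruence subgroup of level $N$ of $G\times\Phi$.
\end{proof}

\section{A form with prescribed symmetries}

We now start the proof of the converse. On a polynomial ring over $\F_2$, we write $Sq^2$ for the derivation that sends each linear form to its square.

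\begin{prop}\label{prop:form}
Let $\Gamma$ be a congruence group. There is a lattice $U$ of rank $r\equiv1\pmod4$ and an embedding $\Gamma\subset\SL(U)$ with the following property. For every sufficiently large even integer $d$, there is a homogeneous polynomial $f$ of degree $d$ on $U$, with integer coefficients, such that
\begin{enumerate}
\item the group $\{g\in\GL(U):f\circ g=\pm f\}$ is $\Gamma\times\{\pm1\}$, and all its elements fix $f$;
\item $f$ is non-zero modulo every prime, and $Sq^2f$ is not a multiple of $f$ modulo $2$;
\item $f$ vanishes at two vectors $u_1,u_2$ that are fixed by $\Gamma$ and belong to a basis of $U$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Gamma$ as the stabilizer of tensors $w_i$ on a lattice $V$, as in Proposition \ref{prop:tensors}. Choose $M\geq2$ with $M\geq a_i,b_i$ for all $i$. Put
\[W=V^M\oplus(V^*)^M\oplus\Z^h,\qquad U=W\oplus\Z^2,\]
where $h\geq1$ is chosen so that the rank of $U$ is $1$ modulo $4$. We denote points of $W$ by $x=(v_1,\ldots,v_M,\xi_1,\ldots,\xi_M,s_1,\ldots,s_h)$ and points of $\Z^2$ by $t=(t_1,t_2)$. The group $\Gamma$ acts diagonally on the $v_i$ and $\xi_j$, and trivially on $s$ and $t$. This action has determinant $1$.

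Each tensor $w_i$ defines a multilinear polynomial in some of the $v$'s and $\xi$'s. Add to these polynomials all the pairings $\langle v_i,\xi_j\rangle$. Choose an odd integer $e\geq3$ that bounds their degrees, and multiply each of them by a power of $s_1$ to bring its degree to $e$. Finally, add the polynomials $s_1^e,\ldots,s_h^e$. Let $\varphi_1,\ldots,\varphi_K$ be a maximal linearly independent subfamily with $\varphi_1=s_1^e$. Note that $K\geq2$.

We first check that an element $\gamma\in\GL(W)$ fixing all the $\varphi_j$ belongs to $\Gamma$. Since $e$ is odd, $\gamma$ fixes each $s_l$. So it fixes the pairings and the multilinear polynomials. The linear forms that vanish on the radical of $\langle v_i,\xi_j\rangle$ are spanned by the coordinates of $v_i$ and $\xi_j$. Intersecting these spaces for different pairs $(i,j)$, we see that $\gamma$ is block diagonal. Invariance of the pairings then forces $\gamma$ to be the diagonal action of one element of $\GL(V)$, and this element fixes the $w_i$. The same polynomials also show that no non-zero $w\in W\otimes\Q$ satisfies $\partial_w\varphi_j=0$ for all $j$.

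Let $d$ be even with $D=d-e>\max(e,2K)$. Let $\psi_1,\ldots,\psi_K$ be the monomials $t_1^{D-b}t_2^b$ for $b=0,2,\ldots,2K-4$ and $b=D$. The $2K$ monomials $t_i\psi_j$ are distinct. The span of the $\psi_j$ does not involve $t_1^{D-1}t_2$, so the only $D$-th powers of linear forms in it are multiples of $t_1^D$ or of $t_2^D$. Define
\[f=\psi_0(t)+\sum_{j=1}^K\psi_j(t)\varphi_j(x),\qquad\psi_0=t_1^{d-1}(t_1+t_2).\]

We prove (1). Clearly $\Gamma\times\{\pm1\}$ fixes $f$. Suppose that $f\circ g=\pm f$. For $u=(u_x,u_t)$, the part of $\partial_u^{e+1}f$ of degree $e$ in $x$ is $\sum_j(\partial_{u_t}^{e+1}\psi_j)\varphi_j$. Since $t_1^D$ and $t_2^D$ are among the $\psi_j$, it follows that $\partial_u^{e+1}f=0$ if and only if $u_t=0$. So $g$ preserves $W$, and we can write
\[g(x,t)=(\gamma x+\beta t,\tau t).\]
We now compare terms according to their degree in $x$.

In degree $e-1$, we get $\sum_j\psi_j(\tau t)(\partial_{\beta t}\varphi_j)(\gamma x)=0$. There is no relation among the $\psi_j$ whose coefficients are linear in $t$. Hence $\partial_{\beta t}\varphi_j=0$ for all $j$, and so $\beta=0$. In degree $e$, we find that $\tau$ preserves the span of the $\psi_j$. Hence it permutes $t_1$ and $t_2$ up to signs. In degree $0$, we get $\psi_0\circ\tau=\pm\psi_0$, which now forces $\tau=\pm1$. After replacing $g$ by $-g$ if necessary, we have $\tau=1$. Then $f\circ g=f$ by the degree $0$ terms, and $\varphi_j\circ\gamma=\varphi_j$ for all $j$ by the degree $e$ terms. So $g\in\Gamma$.

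We prove (2). The coefficient of $t_1^d$ in $f$ is $1$. Suppose that $Sq^2f=\ell f$ modulo $2$ for a linear form $\ell$. The terms of degree $1$ in $x$ show that $\ell$ does not involve $x$. The terms of degree $e+1$ then give $\sum_j\psi_jSq^2\varphi_j=0$. This is impossible, since $Sq^2\varphi_1=s_1^{e+1}$.

For (3), take the basis vectors dual to the coordinates $s_1$ and $t_2$.
\end{proof}

\section{Realization up to a sign}\label{section:X}

Fix $\Gamma$, $U$, $d$ and $f$ as in Proposition \ref{prop:form}. Let $T$ be the torus with $\pi_2BT=U$. The ring $S=H^*(BT;\Z)$ is the ring of integral polynomials on $U$. We write $S_j$ for its part of polynomial degree $j$. Let $P$ be the homotopy fiber of
\[f:BT\to K(\Z,2d).\]

\begin{lemm}\label{lemm:homology}
The group $H_i(P;\Z)$ is zero for odd $i\leq2d+1$ and free for even $i\leq2d$. Moreover $H^{2d}(P;\Z)=S_d/\Z f$.
\end{lemm}

\begin{proof}
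Consider the Serre spectral sequence of $K(\Z,2d-1)\to P\to BT$ with coefficients in $\F_\ell$. In degrees at most $2d+1$, the reduced cohomology of the fiber is spanned by the fundamental class $y$ and, if $\ell=2$, by $Sq^2y$. The class $y$ transgresses to $f$, and multiplication by $f$ is injective on $S\otimes\F_\ell$. The class $Sq^2y$ transgresses to $Sq^2f$, which is non-zero modulo $f$. Hence $H^i(P;\F_\ell)=0$ for all odd $i\leq2d+1$ and all primes $\ell$. Since $P$ is of finite type, this gives the first statement. The second follows from the integral spectral sequence.
\end{proof}

By the lemma and \cite[Proposition 4C.1]{hatcher}, $P$ has a CW model of finite type with no cells of dimension $2d+1$. Let $X$ be its $2d$-skeleton. This is a simply connected finite complex, and the inclusion $X\to P$ is $(2d+1)$-connected.

\begin{prop}\label{prop:sign}
The action on $\pi_2X=U$ gives an isomorphism $\E(X)\cong\Gamma\times\{\pm1\}$.
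\end{prop}

\begin{proof}
The map $[X,X]\to[X,P]$ is bijective because $\dim X\leq 2d$. The map $[P,P]\to[X,P]$ is bijective because $\pi_iP=0$ for $i\geq2d$. So the monoids $[X,X]$ and $[P,P]$ are isomorphic.

Since $H^{2d-1}(P;\Z)=0$, the map $[P,P]\to[P,BT]=\End(U)$ is injective. Its image consists of the endomorphisms $g$ such that $f\circ g$ vanishes in $H^{2d}(P;\Z)$, that is, $f\circ g\in\Z f$. The units of this monoid are given by Proposition \ref{prop:form}(1).
\end{proof}

Let $F$ be the homotopy fiber of $X\to BT$. It is a principal $T$-bundle over $X$, so it is a finite free $T$-complex of dimension $2d+r$. It is $(2d-2)$-connected.

\begin{lemm}\label{lemm:ends}
The group $\E(X)$ acts trivially on $H_{2d-1}(F)\cong\Z$. The group $H_{2d+r}(F)$ is free, and $-1\in\E(X)$ acts on it by $-1$. It contains two classes $a,b$ that are fixed by $\Gamma$ and are linearly independent modulo every prime.
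\end{lemm}

\begin{proof}
The group $H_{2d-1}(F)=\pi_{2d-1}P$ is dual to $\Z f$, and $\E(X)$ fixes $f$. The Serre spectral sequence of $T\to F\to X$ gives
\[H_{2d+r}(F)=H_{2d}(X)\otimes\Lambda^rU=\mathrm{Hom}(S_d/\Z f,\Z)\otimes\Lambda^rU.\]
The element $-1$ acts by $(-1)^{d+r}=-1$, and $\Gamma$ acts trivially on $\Lambda^rU$. Evaluation at $u_1$ and at $u_2$ gives two $\Gamma$-invariant functionals on $S_d/\Z f$. They are independent modulo every prime, as one sees on the $d$-th powers of the two dual coordinates.
\end{proof}

\section{Some homotopy groups of $\Aut(X)$}\label{section:aut}

We now choose the degree $d$.

\begin{nota}
Let $p\equiv1\pmod6$ be a large prime. Put
\[L=\tfrac23(p-1),\qquad d=\tfrac12(L-r+1),\qquad c_j=jL+r+1,\qquad n=c_4.\]
Thus $L=2d+r-1$. Since $L\equiv0$ and $r\equiv1$ modulo $4$, the integer $d$ is even. We take $p$ so large that Proposition \ref{prop:form} applies to $d$ and that $L\geq10(r+1)$.
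\end{nota}

Let $X$ and $F$ be the spaces of Section \ref{section:X} for this value of $d$. In this section, all spectra and all homology and homotopy groups are localized at $p$. Recall that the only non-zero stable stems in degrees below $4p-5$ are $\Z_{(p)}$ in degree $0$ and $\Z/p$ in degree $2p-3$, generated by $\alpha_1$. Our choice of $p$ means that
\[2p-3=3L-1,\qquad\text{so that}\qquad c_1+(2p-3)=n-1.\]
Put $A=H_{2d+r}(F)$, and let $\Lie^k(A)$ be the part of degree $k$ of the free Lie algebra on $A$ over $\Z_{(p)}$.

\begin{prop}\label{prop:aut}
The following statements hold.
\begin{enumerate}
\item We have $\pi_{n+1}\Aut(X)=0$.
\item There are isomorphisms $\pi_{c_1}\Aut(X)\cong\Lie^2(A)$ and $\pi_n\Aut(X)\cong\Lie^5(A)$. They are equivariant for $\E(X)$, which acts on the left-hand sides by conjugation.
\item If $u\in\pi_{c_1}\Aut(X)$ is not divisible by $p$, then $u\circ\alpha_1\neq0$ in $\pi_{n-1}\Aut(X)$.
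\end{enumerate}
\end{prop}

The proof uses the Goodwillie tower of the identity \cite{goodwillie,johnson,aronemahowald}. For a simply connected pointed space $Y$, this tower converges to $Y$. Its $k$-th layer is the infinite loop space of
\[(\partial_k\wedge(\Sigma^\infty Y)^{\wedge k})_{h\Sigma_k}.\]
Here $\partial_k$ is a wedge of spheres of dimension $1-k$, whose homology is the Lie representation of $\Sigma_k$ twisted by the sign. For $k<p$, this spectrum is therefore the summand of $\Sigma(\Sigma^{-1}\Sigma^\infty Y)^{\wedge k}$ cut out by the Dynkin idempotent $\theta_k\in\Z_{(p)}[\Sigma_k]$. This idempotent projects a $k$-th tensor power onto the $k$-th Lie power, and it has augmentation zero for $k\geq2$.

The fiber of $\map(X,X)\to\map(X,BT)$ is the space of sections of the fibration $X\times^h_{BT}X\to X$, whose fiber is $F$. The identity of $X$ corresponds to the diagonal section. Since $\pi_j\map(X,BT)=0$ for $j\geq3$, the group $\pi_j\Aut(X)$ is the $j$-th homotopy group of this space of sections for $j\geq3$.

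We apply the Goodwillie tower fiberwise, with the diagonal as base point, and take sections. This gives a convergent tower with layers $\Omega^\infty\Theta_k$, where $\Theta_k$ is the spectrum of sections of the $k$-th layer over $X$. The construction is functorial for equivalences of $X$.

Let $J$ be the unreduced suspension of $F$. There is a cofiber sequence of $T$-spectra
\[F_+\to S^0\xrightarrow{\chi}J,\]
where we omit $\Sigma^\infty$. For any base point of $F$, we have $\Sigma^\infty F\simeq\Sigma^{-1}J$. So, for $k<p$, the $k$-th layer is the pullback to $X$ of the $T$-spectrum
\[D_k=\theta_k\cdot\Sigma^{1-2k}J^{\wedge k}.\]
Since $X=F_{hT}$, we obtain $\Theta_k\simeq(D_k\wedge F_+^\vee)^{hT}$, where $(-)^\vee$ denotes the Spanier--Whitehead dual.

\begin{lemm}\label{lemm:free}
For $2\leq k<p$, the $T$-spectrum $D_k$ is a retract of $F_+\wedge D_k$.
\end{lemm}

\begin{proof}
We have $J\wedge J=S^0*F*F$, and the two maps $\chi\wedge1,1\wedge\chi:J\to J\wedge J$ are induced by the two inclusions of $F$ in the join $F*F$. These inclusions are equivariantly homotopic.

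Consider $\chi\wedge1:J^{\wedge k}\to J^{\wedge(k+1)}$, and number the factors of the target from $0$ to $k$. By the previous paragraph, its homotopy class is unchanged by composition with each transposition $(0\,i)$. These transpositions generate $\Sigma_{k+1}$. It follows that $(\chi\wedge1)\circ\sigma\simeq\chi\wedge1$ for all $\sigma\in\Sigma_k$. As $\theta_k$ has augmentation zero, $(\chi\wedge1)\circ\theta_k$ is null. So $\chi\wedge1:D_k\to J\wedge D_k$ is null, and $F_+\wedge D_k\to D_k$ has a section.
\end{proof}

Put $I_j=[jL-7(r+1),c_j]$. Since $L\geq10(r+1)$, these intervals are disjoint, and none of them contains $c_j+1$ or $c_j+2$ for any $j$.

\begin{lemm}\label{lemm:windows}
With coefficients in $\Z_{(p)}$ or $\F_p$, the homology of the spectra $\Theta_k$ has the following properties.
\begin{enumerate}
\item The homology of $\Theta_1$ lies in degrees $[-1,L+1]$.
\item For $2\leq k\leq6$, the homology of $\Theta_k$ lies in degrees $I_{k-1}\cup I_k$ and vanishes above degree $kL+1$. Moreover $H_{c_{k-1}}(\Theta_k;\Z_{(p)})\cong\Lie^k(A)$, equivariantly for $\E(X)$.
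\item For $k\geq7$, the spectrum $\Theta_k$ is $(n+2)$-connected.
\end{enumerate}
\end{lemm}

\begin{proof}
The reduced homology of $F$ lies in degrees $[2d-1,L+1]$, and $X$ has dimension $2d$. This gives (1). It also shows that $\Theta_k$ is $(k(2d-2)-2d)$-connected. For $k\geq7$, this number is at least $6L-6r-8>n+2$, which gives (3).

Let $2\leq k\leq6$, and let $H$ be $H\Z_{(p)}$ or $H\F_p$. Since $X$ is finite, $H\wedge\Theta_k\simeq(H\wedge D_k\wedge F_+^\vee)^{hT}$. The cofiber sequence $S^0\to F_+^\vee\to\Sigma J^\vee$ gives a cofiber sequence
\[W_1^{hT}\to H\wedge\Theta_k\to W_2^{hT},\qquad W_1=H\wedge D_k,\quad W_2=H\wedge D_k\wedge\Sigma J^\vee.\]
The homotopy of $W_1$ lies in degrees $[kL-k(r+1)+1,kL+1]\subset I_k$. The homology of $\Sigma J^\vee$ lies in degrees $[-L-1,1-2d]$. Hence the homotopy of $W_2$ lies in degrees $[(k-1)L-k(r+1),c_{k-1}]\subset I_{k-1}$.

We claim that $W_i^{hT}$ has homotopy in the same range as $W_i$, with the same top homotopy group. The upper bound and the statement about the top group hold for all homotopy fixed points. For the lower bound we use the norm map
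\[\Sigma^r(W_i)_{hT}\to W_i^{hT}.\]
It is an equivalence on induced $T$-spectra \cite{klein}, hence on finite extensions of these and on their retracts. By Lemma \ref{lemm:free}, $W_i$ is a retract of $F_+\wedge W_i$, and $F$ is a finite free $T$-complex. So the norm map is an equivalence for $W_i$. Homotopy orbits preserve connectivity, and the claim follows.

It remains to identify the top homotopy group of $W_2$ for $H=H\Z_{(p)}$. The top homology of $J$ is $A$, in the even degree $L+2$. So the top homology of $D_k$ is $\Lie^k(A)$, and the top homotopy group of $W_2$ is $\Lie^k(A)\otimes H^{2d-1}(F)$. These identifications are natural for equivalences of $X$. By Lemma \ref{lemm:ends}, the second factor is the trivial module of rank one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aut}]
All the spectra $\Theta_k$ have homology in degrees at least $-1$, and $n+2<4p-5$. So, for $j\leq n+1$, the only terms of the Atiyah--Hirzebruch spectral sequence that contribute to $\pi_j\Theta_k$ are
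\[H_j(\Theta_k;\Z_{(p)})\qquad\text{and}\qquad H_{j-3L+1}(\Theta_k;\F_p)\cdot\alpha_1.\]

For $j=n+1$, these terms lie in degrees $c_4+1$ and $c_1+2$. They vanish for all $k$ by Lemma \ref{lemm:windows}. This proves (1).

For $j=n$, the second term lies in degree $c_1+1$ and vanishes. The first term vanishes unless $k=5$. The homology of $\Theta_5$ starts in $I_4$, so $\pi_n\Theta_5=H_n(\Theta_5)=\Lie^5(A)$. We have seen that $\pi_{n+1}\Theta_k=0$ for all $k$, and $\pi_{n-1}\Theta_k=0$ for $k\geq6$ by connectivity. The exact sequences of the tower give $\pi_n\Aut(X)\cong\pi_n\Theta_5$.

In degree $c_1$, we have $\pi_{c_1}\Theta_1=\pi_{c_1+1}\Theta_1=0$ and $\pi_{c_1}\Theta_2=H_{c_1}(\Theta_2)=\Lie^2(A)$. The spectra $\Theta_k$ with $k\geq3$ are $c_1$-connected. So $\pi_{c_1}\Aut(X)\cong\pi_{c_1}\Theta_2$. This proves (2).

Finally, let $u\in\pi_{c_1}\Theta_2$ be not divisible by $p$. The product $u\alpha_1$ is represented by a non-zero element of $H_{c_1}(\Theta_2;\F_p)\cdot\alpha_1$. This element could only be hit by a differential from $H_n(\Theta_2)$, which is zero. So $u\alpha_1\neq0$ in $\pi_{n-1}\Theta_2$. Since $\pi_n\Theta_1=0$, this group injects into $\pi_{n-1}$ of the second stage of the tower. This proves (3).
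\end{proof}

\section{Main theorem}

We keep the notation of Section \ref{section:aut}. Let $B=B\Aut(X)$ be the classifying space for fibrations with fiber $X$ \cite{may}, and let
\[Z=S^n\cup_pe^{n+1}\]
be the Moore space. As $p$ is odd, the group $[Z,B]_*$ of pointed homotopy classes is an $\F_p$-vector space. It has a linear action of $\pi_1B=\Gamma\times\{\pm1\}$ and fits in an exact sequence
\[0\to\pi_{n+1}(B)/p\to[Z,B]_*\to\pi_n(B)[p]\to0,\]
where $[p]$ denotes the elements killed by $p$. It is unchanged if we localize the universal cover of $B$ at $p$.

\begin{lemm}\label{lemm:kappa}
There are linearly independent elements $\kappa_+,\kappa_-\in[Z,B]_*$ that are fixed by $\Gamma$ and on which $-1\in\pi_1B$ acts by $+1$ and $-1$ respectively.
\end{lemm}

\begin{proof}
Let $a,b\in A$ be the classes of Lemma \ref{lemm:ends}. Using Proposition \ref{prop:aut}(2), define
\[u=[a,b]\in\pi_{c_1+1}(B)_{(p)},\qquad v=[a,[a,[a,[a,b]]]]\in\pi_{n+1}(B)_{(p)}.\]
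Neither is divisible by $p$, since $a$ and $b$ are part of a basis of $A$. Both are fixed by $\Gamma$. The element $-1$ acts on $A$ by $-1$, so it fixes $u$ and sends $v$ to $-v$.

Let $\kappa_-$ be the image of $v$ in $[Z,B]_*$. It is non-zero and restricts to zero on $S^n$. The map $\alpha_1:S^n\to S^{c_1+1}$ has order $p$, so it extends to $Z$. Let $\kappa_+$ be the composite of such an extension with $u$. Its restriction to $S^n$ is non-zero by Proposition \ref{prop:aut}(3). Hence $\kappa_+$ and $\kappa_-$ are independent, and $\pi_1B$ acts on them as it does on $u$ and $v$.
\end{proof}

Let $X\to Y\to Z$ be the fibration classified by $\kappa=\kappa_++\kappa_-$. The space $Y$ is simply connected and has the homotopy type of a finite complex of dimension at most $n+2d+1$.

\begin{prop}\label{prop:Y}
There is an isomorphism $\E(Y)\cong\Gamma$.
\end{prop}

\begin{proof}
We first show that the self-equivalences of $Y$ are fiberwise. We have $\pi_iZ=0$ for $n<i<\min(2n-1,n+2p-3)$, and this range contains $n+1,\ldots,n+2d+2$. So we may replace $Z$ by $K(\F_p,n)$ when computing $\pi_0$ and $\pi_1$ of $\map(Y,Z)$ and of $\map(Z,Z)$. Since $n-1>2d$, the Serre spectral sequence gives
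\[H^n(Y;\F_p)=H^n(Z;\F_p)=\F_p,\qquad H^{n-1}(Y;\F_p)=H^{n-1}(Z;\F_p)=0.\]
Thus $\map(Z,Z)\to\map(Y,Z)$ is a bijection on components, and the components of both spaces are simply connected. In particular $\E(Z)=\F_p^\times$ and $\pi_1\Aut(Z)=0$.

It follows that a self-map of $Y$ covers a self-map of $Z$, and that this lifting is unique up to homotopy. If the first map is an equivalence, then so is the second, as one sees on $H^n(-;\F_p)$. Hence $\E(Y)$ is the group of components of the space of self-equivalences of the arrow $Y\to Z$. This space is the homotopy fiber over $\kappa$ of the map
\[\Aut(Z)\to\map(Z,B),\qquad h\mapsto\kappa\circ h.\]
We obtain an exact sequence
\[1\to\pi_1(\map(Z,B),\kappa)\to\E(Y)\to\F_p^\times.\]

An element $\lambda\in\F_p^\times$ is in the image of the last map if and only if $\lambda\kappa$ is freely homotopic to $\kappa$. This means that $\lambda\kappa$ lies in the $\pi_1B$-orbit of $\kappa$, which is $\{\kappa_++\kappa_-,\kappa_+-\kappa_-\}$. By linear independence, $\lambda=1$. So $\E(Y)\cong\pi_1(\map(Z,B),\kappa)$.

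Now consider the evaluation fibration $\map_*(Z,B)\to\map(Z,B)\to B$. Since $Z$ is a suspension, each component of the fiber has fundamental group $[\Sigma Z,B]_*$. This group is an extension of
\[\pi_{n+1}(B)[p]=\pi_n\Aut(X)[p]\qquad\text{by}\qquad\pi_{n+2}(B)/p=\pi_{n+1}\Aut(X)/p.\]
Both vanish by Proposition \ref{prop:aut}, since $\Lie^5(A)$ is torsion-free. So $\pi_1(\map(Z,B),\kappa)$ is the stabilizer of $\kappa$ in $\pi_1B=\Gamma\times\{\pm1\}$. By Lemma \ref{lemm:kappa}, this stabilizer is $\Gamma$.
\end{proof}

\begin{theo}
A group $\Gamma$ is isomorphic to $\E(Y)$ for some simply connected finite complex $Y$ if and only if it is a congruence group. In that case, there are infinitely many homotopy types of such complexes $Y$.
\end{theo}

\begin{proof}
The condition is necessary by Theorem \ref{theo:necessary} and sufficient by Proposition \ref{prop:Y}. The construction applies to every sufficiently large prime $p\equiv1\pmod6$. The first non-zero homotopy group of $Y$ above degree $2$ lies in degree $2d-1$, and $d$ determines $p$. So different primes give different homotopy types.
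\end{proof}

\begin{rem}
The case $\Gamma=1$ gives non-contractible simply connected finite complexes all of whose self-equivalences are homotopic to the identity.
\end{rem}

\end{document}
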